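\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\title{The limiting distribution of the chromatic number\\ of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting distribution of the chromatic number of $G_{n,1/2}$ as $n\to\infty$ outside a set of density zero. The limit is Gaussian, and we give its scale up to a factor $1+o(1)$. Apart from an error of smaller order, the chromatic number is a linear function of the numbers of independent sets of the two largest sizes. For these $n$ this proves the case $p=1/2$ of conjectures of Heckel and Riordan on the limit law and its source.
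\end{abstract}

\section{Introduction}

Let $X_t$ be the number of independent $t$-sets in the random graph $G_{n,1/2}$, and let $\mu_t=\binom nt2^{-\binom t2}$ be its mean. Bollob\'as and Erd\H{o}s \cite{BE} and Matula \cite{Matula} showed that the independence number takes one of two values with high probability (whp). The number of maximum independent sets is much less stable, and swings between $O(1)$ and $n^{1+o(1)}$ as $n$ grows. Bohman, Michelen and Mubayi \cite{BMM} recently showed that this swing governs the largest $K_r$-free set of vertices. That set is a union of boundedly many nearly independent sets, and its size is determined by a few Poisson counts. They observe that the same swing lies behind the fluctuations of the chromatic number $\chi$. A coloring uses about $n/(2\log_2n)$ independent sets. Can its distribution also be read off from a few counts?

Bollob\'as \cite{B88} found the asymptotic value of $\chi(G_{n,1/2})$, and Heckel \cite{H18} determined $n/\chi$ up to $o(1)$. Shamir and Spencer \cite{SS} proved concentration on about $\sqrt n$ values, which Alon improved by a logarithmic factor (see \cite{Scott}). In answer to questions of Bollob\'as and Erd\H{o}s, Heckel \cite{H21} and then Heckel and Riordan \cite{HR} showed that the width is at least $n^{1/4-o(1)}$, and in fact $n^{1/2-o(1)}$, for infinitely many $n$. The Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith (see \cite{HR}) predicts the exponent of the width.

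We are concerned with the finer conjectures of Heckel and Riordan \cite[Section 1.3.2]{HR}. These assert that $\chi$ is asymptotically normal and is predicted, to within a vanishing fraction of its width, by a count of independent sets. The closest earlier work at constant density is that of Heckel and Panagiotou \cite{HP}. They prove two-point concentration when the number of edges is fixed and color classes of the two largest sizes are forbidden. Gaussian fluctuations in a range with $p\to1$ were obtained by Yan \cite{Yan}.

We prove both assertions at $p=1/2$ for almost all $n$, and we find the exact scale. We describe the answer in Section \ref{sec:heur}, state the theorem in Section \ref{sec:thm}, and outline the proof in Section \ref{sec:outline}.

\subsection{Two sources of fluctuation: a heuristic description}\label{sec:heur}

Suppose that $\mu_a=n^\theta$ with $0<\theta<1$, so that the independence number is $a$ whp. Following \cite{HR}, imagine that a $k$-coloring appears as soon as the expected number of them, given $X_a$ and $X_{a-1}$, exceeds $1$. One more color multiplies this expectation by $e^{(1+o(1))\Lambda}$, where
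\[\Lambda=\frac{2}{\log2}\log^2n.\]
One more independent $a$-set multiplies it by about $n/(a\mu_a)$. One more independent $(a-1)$-set multiplies it by about $1+m/\mu_{a-1}$, where $m$ is the number of color classes of size $a-1$.

There are two candidates for the proportion $m/k$. The unconstrained optimum is
\[y_1=\frac1{H(r)},\qquad\text{where}\quad H(r)=\sum_{i\ge0}r^i2^{-\binom i2}\quad\text{and $r>0$ solves}\quad\frac{rH'(r)}{H(r)}=\frac2{\log2}-\theta.\]
But the graph may not contain this many \emph{disjoint} independent $(a-1)$-sets. The first moment limits the proportion to the root $y_2\in(0,1)$ of
\[\int_0^{y_2}\bigl(\theta+2\log_2(1-x)\bigr)\,dx=0.\]
We set $y_*=\min\{y_1,y_2\}$. The second constraint takes over for $\theta$ below about $0.029$, a change of behavior noticed in \cite{HP}.

\subsection{The limit law}\label{sec:thm}

With $\theta=\log\mu_a/\log n$, define
\[c_a=\log\frac{n}{a\mu_a},\qquad c_{a-1}=\frac{y_*n}{a\mu_{a-1}},\qquad\sigma_n=\frac1\Lambda\sqrt{c_a^2\mu_a+c_{a-1}^2\mu_{a-1}}\,.\]

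\begin{theorem}\label{thm:main}
Fix $\eps>0$. Let $n\to\infty$ along any sequence for which there are integers $a=a(n)$ with $n^\eps\le\mu_a=o(n/\log^2n)$. Then there are integers $k_n$ such that
\[\frac{\chi(G_{n,1/2})-k_n}{\sigma_n}\longrightarrow N(0,1)\]
in distribution. Moreover,
\[\chi(G_{n,1/2})=k_n-\frac{c_a(X_a-\mu_a)+c_{a-1}(X_{a-1}-\mu_{a-1})}{\Lambda}+o_{\PP}(\sigma_n).\]
\end{theorem}

The theorem remains true if $\eps\to0$ slowly enough. It then omits only integers $n$ for which $2\log_2n-2\log_2\log_2n+2\log_2e$ is within $o(1)$ of an integer, and these have density zero. It includes the values near $\theta=1/2$, where both counts matter. These were left out of the conjectures in \cite{HR}.

\subsection{Reduction to the largest independent sets}\label{sec:outline}

We never compute $k_n$. Instead we count the partial colorings that use only the largest independent sets, and weight each by the expected number of ways to finish it with $k$ colors in all. Call the total $W_k$. In Sections \ref{sec:lower} and \ref{sec:upper} we show that $\chi$ is within $n^{0.249}$ of the point where $W_k$ crosses $1$. The upper bound adapts the minimal fragment argument of Park and Pham \cite{PP}.

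In Section \ref{sec:lin} we show that $\log W_k$ is nearly linear in $X_a$ and $X_{a-1}$. We do this by studying the effect of one new independent set, as in the cavity method for spin glasses. The case $y_2\le y_1$ is the hardest, since the partial colorings are then almost as large as possible. There we use Chatterjee's principle \cite{Cha} that sensitivity to noise forces small variance.

\section{Preparations for the proof of Theorem \ref{thm:main}}

Write $G=G_{n,1/2}$. Passing to a subsequence, we assume that $\log\mu_a/\log n$ converges, and from now on $\theta\in(0,1]$ is its limit. This changes $y_*$ by $o(1)$. We distinguish three cases.
\begin{itemize}
\item The \emph{sparse} case: $\theta>0.755$. Put $b=a$.
\item The \emph{free} case: $\theta\le0.755$ and $y_1<y_2$. Put $b=a-1$.
\item The \emph{tight} case: $\theta\le0.755$ and $y_1\ge y_2$. Put $b=a-1$.
\end{itemize}
A set is \emph{large} if its size lies in $[b,a]$. We have $H(3)=13.40\ldots$ and $3H'(3)/H(3)=2.127\ldots<2/\log2-0.755$. Hence $y_1<0.075$ in the free and tight cases. In the tight case $y_2<0.075$, which gives $\theta<0.12$.

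\subsection{Useful asymptotics}

Put $d_t=t!\,2^{t(t-1)/2}$ for real $t\ge1$, and $\mu_t(u)=(u)_t/d_t$ for integer $t$, where $(u)_t$ is the falling factorial.

\begin{fact}\label{fact:num}
We have $a=2\log_2n-2\log_2\log_2n+O(1)$. Uniformly for $n/2\le u\le n$,
\begin{align}
\mu_t(u)&=n^{\theta+a-t+2\log_2(u/n)+o(1)}&&\text{for }t=a+O(1),\label{eq:mu}\\
\tfrac1t\log(n^t/d_t)&=\tfrac{\log2}{2}(\theta+a-t)+o(1)&&\text{for real }t\sim a,\label{eq:d}\\
\sum_{r=2}^{t-1}\binom ar^2\frac1{\mu_r(u)}&\le n^{o(1)}\Bigl(\frac1{n^2}+\frac1{\mu_{t-1}(u)}\Bigr)&&\text{for }t\in\{a-1,a\}.\label{eq:sum}
\end{align}
\end{fact}
\begin{proof}
The first three statements follow from Stirling's formula and $\mu_{t+1}/\mu_t=2^{-t}(n-t)/(t+1)$. In \eqref{eq:sum} consecutive terms have ratio $2^rn^{-1+o(1)}$, and the terms with $a/3\le r\le2a/3$ are $e^{-\Omega(a^2)}$. So the two end terms dominate.
\end{proof}

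Note that $2\log_2(0.92)>-0.2406$. For $t,t'\in\{a-1,a\}$, consider the pairs of independent sets of sizes $t,t'$ that share at least two vertices, with neither containing the other. By \eqref{eq:sum}, their expected number is at most
\begin{equation}\label{eq:pairs}
n^{o(1)}\bigl(\mu_t\mu_{t'}/n^2+\min\{\mu_t,\mu_{t'}\}/n\bigr).
\end{equation}
In particular $\Var X_t=O(\mu_t)$ for $b\le t\le a$.

A \emph{packing} $\cC$ is a family of disjoint sets of size at most $a$. It is \emph{independent} if all its members are. Write $V(\cC)$ for its vertex set, $E(\cC)$ for the set of pairs inside its members, and $v(\cC),e(\cC)$ for their sizes. Its \emph{profile} $\bk=(k_t)$ lists the number of members of each size, and $|\bk|=\sum k_t$. The expected number of independent packings with profile $\bk$ in a given $u$-set is
\[\Phi_u(\bk)=\frac{(u)_{v(\bk)}}{\prod_tk_t!\,d_t^{k_t}},\qquad v(\bk)=\sum_ttk_t.\]
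We write $\binom{\bk}{\bl}=\prod_t\binom{k_t}{\ell_t}$.

\begin{fact}\label{fact:pack}
Let $\cC$ be a uniformly random packing with profile $\bk$ in a $u$-set. Let $\cS$ and $\cD$ be vertex-disjoint packings in that set, let $\bl$ be the profile of $\cS$, and let $R=u-v(\cS)$. The probability that $\cS\subseteq\cC$ and every member of $\cD$ lies inside a member of $\cC$ is at most
\[2^{-e(\cS)}\frac{\binom{\bk}{\bl}}{\Phi_u(\bl)}\cdot\frac{\prod_{D\in\cD}R\,(a)_{|D|}}{(R)_{v(\cD)}}.\]
\end{fact}
\begin{proof}
By symmetry the first factor is $\PP(\cS\subseteq\cC)$. Given this event, place the other $R$ vertices in a fixed pattern by a random bijection. There are at most $R\,(a)_{|D|}$ acceptable placements of each $D$.
\end{proof}

\subsection{The weighted count}

Call $k=k(n)$ \emph{admissible} if $n/k=\theta+a-1-2/\log2+o(1)$. Throughout, $k$ is admissible. A packing $M$ of large sets, with profile $\bm$, is \emph{allowed} if $v(M)\le0.08n$ and $m_a\le8\mu_a$. For such $M$ put
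\[U=[n]\setminus V(M),\qquad u=|U|,\qquad j=k-|M|,\]
\begin{equation}\label{eq:g}
g_k(M)=g_k(\bm)=\frac{u!}{j!}\min_{\zeta>0}\frac{Q(\zeta)^j}{\zeta^u},\qquad Q(\zeta)=\sum_{t=1}^{b-1}\frac{\zeta^t}{d_t}.
\end{equation}
The expected number of partitions of $U$ into $j$ independent sets of size less than $b$ is $(u!/j!)[\zeta^u]Q(\zeta)^j$, which is at most $g_k(M)$. Put $g_k(M)=0$ if $M$ is not allowed, and define
\[W_k(G)=\sum_{M\text{ independent in }G}g_k(M).\]
We often omit $k$. A \emph{Gibbs sample} is an independent $M$ chosen with probability $g(M)/W$. We write $\langle\cdot\rangle$ for the average over independent Gibbs samples, with the graph fixed. For an allowed $M$ and a large $t$-set $B\subseteq U$, put $z_t(M)=g(M\cup\{B\})/g(M)$.

Let $\zeta$ be the minimizer in \eqref{eq:g} and put $p_t=\zeta^t/(d_tQ(\zeta))$ for all $t$. Then $(p_t)_{t<b}$ is a probability distribution with mean $u/j$. It is the discrete Gaussian profile of \cite{HR,HP}.

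\begin{fact}\label{fact:g}
The following hold uniformly over allowed $M$.
\begin{enumerate}
\item[(a)] $p_t=\Theta(1)$ for $t=a+O(1)$, and $\sum_{t<b}p_te^{x(u/j-t)}\le e^{3x^2/4}$ for all real $x$.
\item[(b)] If $z_t(M)\ne0$ then $z_t(M)=(1+o(1))jp_t/\mu_t(u)$.
\item[(c)] $\log(g_{k+1}(M)/g_k(M))=(1+o(1))\Lambda$ and $\log(\Phi_n(\bm)g_k(\bm))=o(n)$.
\item[(d)] If $b=a-1$ then $jp_b/k=q(m_b/k)+o(1)$, for a continuous decreasing function $q$ with $q(y_1)=y_1$.
\end{enumerate}
\end{fact}
\begin{proof}
With $r=b2^{b-1}/\zeta$ we have $p_{b-i}/p_b=r^i2^{-\binom i2}(b)_i/b^i$. Since $b-u/j\in[2.1,3.2]$, we have $r=\Theta(1)$. So for $t=a+O(1)$, up to $o(1)$, the number $p_t$ is a positive continuous function of $b-u/j$.

If $b=a-1$ and $y=m_b/k$, then $b-u/j=(2/\log2-\theta)/(1-y)+o(1)$. Thus (d) holds with $q(y)=(1-y)/(H(r)-1)$, where $r$ solves $rH'(r)/(H(r)-1)=(2/\log2-\theta)/(1-y)$ and so increases with $y$.

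For (b), the ratio $z_t(M)$ lies between the values of $jp_t/\mu_t(u)$ at the two minimizers involved. In the same way $g_{k+1}/g_k$ lies between two values of $Q(\zeta)/(j+1)$, and $\log Q(\zeta)\sim\binom b2\log2\sim\Lambda$. Also $\Phi_n(\bm)g_k(\bm)=e^{O(k)}n!/(k!\,d_{n/k}^k)$, which is $e^{o(n)}$ by \eqref{eq:d}. This proves (c).

For the last part of (a) it is enough to show that the variance of $(p_t)_{t<b}$ is at most $3/2$ for \emph{every} $\zeta>0$. Take two independent samples and condition on their sum. Their difference $x$ has a fixed parity, and its law is proportional to $2^{-x^2/4}$ times a nonincreasing function of $|x|$. So its second moment is at most $\sum x^22^{-x^2/4}/\sum2^{-x^2/4}$, with both sums over that parity. For either parity this is $2.88\ldots<3$.
\end{proof}

\subsection{Harris's inequality and noise}

Harris's inequality \cite{Harris} says that under a product measure an increasing function and a decreasing function have nonpositive covariance.

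\begin{fact}\label{fact:harris}
Let $M$ be a Gibbs sample and let $\cB$ be a property preserved by deleting edges. For every allowed $M_0$,
\[\PP(G\in\cB\mid M=M_0)\le\PP(G\in\cB\mid M_0\text{ is independent}).\]
\end{fact}
\begin{proof}
The first conditional law is the second one weighted by $1/W$, and $1/W$ increases when edges are added.
\end{proof}

For $0\le\rho\le1$, form $G^\rho$ by resampling each pair of $G$ with probability $1-\rho$. In terms of the Fourier expansion on the discrete cube,
\begin{equation}\label{eq:noise}
\E[f(G)f(G^\rho)]=\sum_S\hat f(S)^2\rho^{|S|}.
\end{equation}
Writing $\partial_ef=(f(G-e)-f(G+e))/2$, it follows that
\begin{equation}\label{eq:var}
\Var f=\int_0^1\sum_e\E[\partial_ef(G)\,\partial_ef(G^\rho)]\,d\rho.
\end{equation}

\subsection{Sizes and overlaps of Gibbs samples}

In this subsection $b=a-1$. Write $\Phi_u(m)$ and $g(m)$ for the profile consisting of $m$ sets of size $b$. By \eqref{eq:mu}, for $m\le0.08n/b$,
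\begin{equation}\label{eq:phi}
\log\Phi_n(m)=k\log n\Bigl(\int_0^{m/k}(\theta+2\log_2(1-x))\,dx+o(1)\Bigr).
\end{equation}
Call such an $m$ \emph{plausible} if $\Phi_n(m)\ge e^{-\sqrt n}$. Put $\Gamma(m)=\Phi_n(m)g(m)$, and let $\Gamma^*$ be its maximum over plausible $m$. Fact \ref{fact:g} gives
\[\Gamma(m+1)/\Gamma(m)=(q(m/k)+o(1))\,k/(m+1).\]
So for each fixed $\eta>0$, every plausible $m$ with $|m/k-y_*|>\eta$ has $\Gamma(m)\le e^{-\Omega(k)}\Gamma^*$. Choose $\eta_n\to0$ so slowly that every plausible $m$ with $|m/k-y_*|>\eta_n$ has $\Gamma(m)\le e^{-k/\log n}\Gamma^*$. The other plausible $m$ are \emph{typical}, and a packing is typical if $m_b$ is.

In the free case put $w=n^{1-\min\{\theta/2,\,0.1\}}$. In the tight case, strict concavity of the integrand in \eqref{eq:phi} lets us fix $0<\kappa<\theta/4$ with
\begin{equation}\label{eq:kappa}
\theta+2\log_2(1-y_2)<-\theta-3\kappa,
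\end{equation}
and we put $w=n^{1-\theta/2-\kappa}$. In both cases $w\ge\max\{n^{0.9},n^{1-3\theta/4}\}$. Put $w'=w\log^5n$.

\begin{lemma}\label{lem:second}
Let $m,m'$ be typical. Let $M,M'$ be independently and uniformly chosen packings of $m$ and $m'$ sets of size $b$. Let $h$ count the pairs $B\in M$, $B'\in M'$ with $2\le|B\cap B'|<b$. Then
\[\E\bigl[2^{|E(M)\cap E(M')|+h}\,\one\{|M\cap M'|=\ell\}\bigr]\le e^{n^{1/4}}\sqrt{T_\ell(m)T_\ell(m')},\qquad T_\ell(m)=\binom m\ell^2\Big/\Phi_n(\ell).\]
Moreover $T_\ell(m)\le e^{w-\min\{\ell,m-\ell\}}$, and in the free case $T_\ell(m)\le e^{w-\ell}$.
\end{lemma}
\begin{proof}
Fix $M'$ and apply Fact \ref{fact:pack}, with $\cS=M\cap M'$ and with $\cD$ the family of the $h$ intersections. Here $(R)_{v(\cD)}\ge(0.92n)^{v(\cD)}$. So summing over $\cD$ gives a factor at most
\[\exp\Bigl(2n^2\sum_{r=2}^{b-1}\binom ar^2\frac{1}{\mu_r(0.92n)}\Bigr)\le e^{n^{1/4}},\]
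by \eqref{eq:sum}. Summing over $\cS$ proves the first claim.

Fix a small $\eta>0$. We use $x^i/i!\le e^{ex-i}$. If $\ell\le\eta k$ then
\[T_\ell(m)\le\bigl(m^2/\mu_b(n-\ell b)\bigr)^\ell/\ell!\le n^{(1-0.8\theta)\ell}/\ell!\le e^{w-\ell}.\]
If $\ell>\eta k$ then $T_\ell(m)=e^{-\Omega(n)}$ by \eqref{eq:phi}, unless we are in the tight case and $i=m-\ell\le\eta k$. In that event \eqref{eq:kappa} gives $\mu_b(n-\ell b)\le n^{1-\theta-3\kappa}$, and so
\[T_\ell(m)=\binom mi\frac{\Phi_{n-\ell b}(i)}{\Phi_n(m)}\le e^{\sqrt n}\,\frac{n^{(2-\theta-3\kappa)i}}{i!^2}\le e^{w-i}.\qedhere\]
\end{proof}

Two packings $M,M'$ are \emph{near} if $|M\triangle M'|\le w'$. They are \emph{far} if $|M\cap M'|\le w'$ and $\bigl||U\cap U'|-uu'/n\bigr|\le2n/a^2$. For a far pair and a uniformly random $t$-set $B$ with $b\le t\le a$,
\begin{equation}\label{eq:far}
\PP(B\subseteq U\cap U')=(1+o(1))\,\PP(B\subseteq U)\,\PP(B\subseteq U').
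\end{equation}

\begin{lemma}\label{lem:gibbs}
Let $0\le\rho\le1$, and let $M$ and $M'$ be Gibbs samples for $G$ and $G^\rho$, independent given the graphs. With probability at least $1-e^{-n^{0.4}}$ the following hold.
\begin{enumerate}
\item[(a)] $W(G)\ge\Gamma^*e^{-w\log^3n}$, and $M$ and $M'$ are typical.
\item[(b)] $M$ and $M'$ are near or far. In the free case, and whenever $1-\rho\ge w'/n$, they are far.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim we use a sequential coupling in the manner of Marton \cite{Marton}. Let $m$ attain $\Gamma^*$, and let $N$ count the independent packings of $m$ sets of size $b$. Choose a uniformly random packing $M_0$ with this profile, and delete $E(M_0)$ from a copy of $G_{n,1/2}$. The resulting graph $G_0$ has density $N/\Phi_n(m)$ with respect to $G_{n,1/2}$.

Expose the pairs $e_1,e_2,\dots$ of $G_0$ in order. Let $\pi_i$ be the probability that $e_i\in E(M_0)$ given the earlier pairs, so that $e_i$ is absent with conditional probability $(1+\pi_i)/2$. The chain rule for relative entropy, Jensen's inequality and Lemma \ref{lem:second} give
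\[\tfrac12\sum_i\E\pi_i^2\le\E\log\frac{N(G_0)}{\Phi_n(m)}\le\log\frac{\E N(G)^2}{\Phi_n(m)^2}\le2w.\]
Now add each absent $e_i$ with probability $\pi_i/(1+\pi_i)$, using fresh randomness. The new graph is distributed as $G$, and the expected number of its edges in $E(M_0)$ is at most $\sum\E\pi_i^2\le4w$.

Given both graphs, $M_0$ is uniform among $N(G_0)$ packings, and $\PP(N(G_0)\le\Phi_n(m)/4)\le1/4$. So with probability at least $1/2$ there are at least $\Phi_n(m)/8$ packings whose members contain at most $32w$ edges of $G$ in total. Remove $\lceil32w\rceil$ members from each to make it independent. Since $z_t\le n^{O(1)}$, this shows that $W\ge\Gamma^*e^{-O(w\log^2n)}$ with probability at least $1/2$. Changing the edges at one vertex changes $\log W$ by $O(\log^2n)$. By the Azuma--Hoeffding inequality, the bound on $W$ in (a) therefore fails with probability at most $e^{-\sqrt n}$.

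With probability at least $1-ne^{-\sqrt n}$, every allowed independent packing has plausible $m_b$. Members of size $a$ may be ignored: all choices for them together multiply a weight by at most $e^{O(\mu_a\log^2n)}\le e^w$, and they cover $o(w)$ vertices. The expected weight of plausible packings that are not typical is at most $n\Gamma^*e^{w-k/\log n}$. This proves (a).

For (b), consider typical $m,m'$. The expected total weight of the pairs with a given property is at most
\[(e^w\Gamma^*)^2\,\E\bigl[(1+\rho)^{|E(M)\cap E(M')|}\,\one\{\text{the property holds}\}\bigr],\]
where $M,M'$ are now as in Lemma \ref{lem:second}. By (a), we may discard any property for which the last expectation is $e^{-\Omega(w')}$. By Lemma \ref{lem:second}, this discards all pairs except those with $h\le w'$ and either $\ell\le w'/4$ or $m-\ell,m'-\ell\le w'/4$.

Pairs of the second kind are near. In the free case they are discarded as well. They are also discarded if $1-\rho\ge w'/n$, because we then gain a factor $((1+\rho)/2)^{\ell\binom b2}\le e^{-w'}$. For pairs of the first kind, $|E(M)\cap E(M')|\le w'a^2$. The hypergeometric variable $|U\cap U'|$ deviates from its mean by $n/a^2$ with probability at most $e^{-n/a^4}$. So those that are not far are discarded.
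\end{proof}

\section{The lower bound: too little weight to finish a coloring}\label{sec:lower}

\begin{lemma}\label{lem:lower}
If $\E\log W_k=o(k)$, then $\PP(\chi(G)\le k\text{ and }W_k\le1/n)=o(1)$.
\end{lemma}
\begin{proof}
If $\chi(G)\le k$ then $G$ has a partition into exactly $k$ independent sets. Whp $X_{a+1}=0$ and $X_a\le8\mu_a$. We claim that whp the large classes of every such partition form an allowed packing. This is clear in the sparse case, and it follows from \eqref{eq:phi} if $y_2\le0.077$.

Otherwise $m_0=\lfloor0.076k\rfloor$ is plausible, and $\Gamma(m_0)\le\Gamma^*\le e^{o(k)}$ by Lemma \ref{lem:gibbs}(a). Bound the expected number of partitions whose large classes have profile $\bm$ by $\Phi_n(\bm)(u!/j!)Q(\zeta)^j\zeta^{-u}$, with $\zeta$ held at the minimizer for $m_0$. Each class of size $b$ beyond the first $m_0$ multiplies this bound by $jp_b/(m_b+1)\le0.99$, and each class of size $a$ multiplies it by $O(k)$. So the expected number of partitions with $m_b\ge0.079k$ and $m_a\le8\mu_a$ is $e^{-\Omega(k)}$. This proves the claim.

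Condition on an allowed $M$ being independent. The event $W\le1/n$ is increasing, and the event that a given partition of $U$ is independent is decreasing. By Harris's inequality, the probability in the lemma is at most
\[o(1)+\sum_Mg(M)\,\PP(M\text{ is independent},\,W\le1/n)=o(1)+\E[W\one\{W\le1/n\}]=o(1).\qedhere\]
\end{proof}

\section{The upper bound: completing a packing with few defects}\label{sec:upper}

The goal of this section is the following converse.

\begin{lemma}\label{lem:upper}
We have $\PP(W_k\ge1\text{ and }\chi(G)>k+n^{0.249})=o(1)$.
\end{lemma}

Let $M$ be a Gibbs sample. Given $M$, let $\cC$ be a uniformly random packing in $U$, chosen without looking at $G$, with profile
\[k_t=\lfloor(1-n^{-0.752})jp_t\rfloor\qquad(t<b).\]
It leaves $\Theta(n^{0.248})$ vertices of $U$ uncovered. By Fact \ref{fact:g}(a) its members have size $a-O(\sqrt{\log n})$. For these sizes \eqref{eq:mu} gives, in all three cases,
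\begin{equation}\label{eq:many}
\mu_t(u)\ge\mu_{b-1}(u)\ge n^{1.755-o(1)}.
\end{equation}
Deleting $E(\cC)$ from $G$ nearly produces a $k$-coloring. We will show that a very small subset of these deletions already produces one.

Put $\delta=0.001$. A set is \emph{isolated} if every vertex outside it has at most $(1-\delta)a$ non-neighbors in it. If two distinct independent sets share more than $(1-\delta)a$ vertices, then one of them is not isolated. A large set $B$ is \emph{heavy} for $M$ if $|B\cap V(M)|\ge|B|/2$ and $B$ meets each member of $M$ in at most $(1-\delta)a$ vertices. Call $M$ \emph{good} if at most $n^{0.1}$ of its members are not isolated and at most $n^{0.1}$ independent sets are heavy for it.

\begin{fact}\label{fact:good}
Whp $M$ is good and at most $n^{0.1}$ members of $\cC$ are not isolated.
\end{fact}
\begin{proof}
By Fact \ref{fact:harris} we may fix $M$ and $\cC$ and condition only on $M$ being independent. Each member then fails to be isolated with probability at most $n\,\PP(\mathrm{Bin}(a,1/2)>(1-\delta)a)\le n^{-0.95}$.

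A $t$-set $B$ is independent with probability $2^{-\binom t2+e(\cD)}$, where $\cD$ consists of its intersections of size at least two with members of $M$. If $B$ is heavy then $9^{|B\cap V(M)|}3^{-t}\ge1$. For a uniformly random $B$ and fixed $\cD$ we have
\[\E\bigl[9^{|B\cap V(M)|}\one\{V(\cD)\subseteq B\}\bigr]\le(9a/n)^{v(\cD)}1.64^t,\]
because $v(M)\le0.08n$. Summing over $\cD$, the expected number of heavy independent $t$-sets is at most
\[\mu_t\Bigl(\frac{1.64}3\Bigr)^t\exp\Bigl(\sum_{2\le r\le(1-\delta)a}n(9a^2/n)^r2^{\binom r2}\Bigr)\le n^{1.756-1.74}.\]
Markov's inequality finishes the proof.
\end{proof}

For the next two lemmas fix an allowed profile $\bm$ and a profile $\bl\le\bk$. Put
\[R=u-v(\bl),\qquad L=\log(u/R),\]
and assume that $R\le0.58u$. Thus $L\ge0.544$ and $R=\Omega(n^{0.248})$.

\begin{lemma}\label{lem:avoid}
Suppose that $G$ has at most $n^{1.756}$ large independent sets, and let $|S|=u-R$. The number of good independent packings with profile $\bm$ that avoid $S$ is at most
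\[N_R=\exp\bigl(\min\{0.53R,\,0.021n\}+o(RL)\bigr).\]
\end{lemma}
\begin{proof}
Fix one such packing $M$ and let $M'$ be another. Then $|V(M')\setminus V(M)|\le R$. Since both are good, all but $3n^{0.1}$ members of $M'\setminus M$ have at least $b/2$ vertices outside $V(M)$. Hence $|M'\setminus M|\le r:=\min\{2R/b+3n^{0.1},\,0.08n/b\}$. There are at most $(en/r)^r(en^{1.756}/r)^r$ choices for $M'$. The claim follows since $\log n/b\to(\log2)/2$.
\end{proof}

\begin{lemma}\label{lem:gain}
We have
\[\binom{\bk}{\bl}^2\frac{g(\bm)}{\Phi_u(\bl)}\le\exp\bigl(-R(L-0.601\sqrt L-0.004)+o(RL)\bigr).\]
\end{lemma}
\begin{proof}
For $t<b$ put $h_t=jp_t-\ell_t$, and let $h=\sum h_t$. Then $\sum th_t=R$. Put $\tau=R/h$. By Jensen's inequality and Fact \ref{fact:g}(a), $he^{x(u/j-\tau)}\le je^{3x^2/4}$ for all $x$. Optimizing gives $\tau\ge u/j-\sqrt{3\log(j/h)}$. In particular $\tau\sim a$ and $\log(j/h)=L+o(1)$. Also $\binom{\bk}{\bl}\le(ej/h)^h=e^{o(RL)}$.

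Use $\ell_t!\le n(jp_t/e)^{\ell_t}$ and $j!\ge(j/e)^j$, and then $jp_t\ge h_t$ and the convexity of $\log d_t$. This gives
\[\frac{g(\bm)}{\Phi_u(\bl)}\le n^aR!\prod_t\Bigl(\frac e{jp_td_t}\Bigr)^{h_t}\le n^aR!\Bigl(\frac{ea}{hd_\tau}\Bigr)^h.\]
By \eqref{eq:d}, the logarithm of the right side is
\[R\Bigl(\log\frac Rn-1+\frac{\log2}2(\theta+a-1-\tau)+o(L)\Bigr).\]
Admissibility and $m_a=o(k)$ give $\theta+a-1-u/j\le(2/\log2)(n/u)+o(1)$. So the bracket is at most
\[-L+\tfrac{\log2}2\sqrt{3L}+\bigl(n/u-1-\log(n/u)\bigr)+o(L).\]
The third term is less than $0.004$, since $u\ge0.92n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Fix an allowed $\bm$. Let $\cB$ be the event that $M$ has profile $\bm$, the conclusion of Fact \ref{fact:good} holds, $G$ has at most $n^{1.756}$ large independent sets, $W\ge1$, and $\chi(G)>k+n^{0.249}$. It is enough to show that $\PP(\cB)\le n^{-3}$.

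Call a graph \emph{covered} if it has an independent packing with profile $\bm+\bk$ in which at most $2n^{0.1}$ members are not isolated. For every covered graph $G'$ fix one such packing $\Pi(G')$. On $\cB$ the graph $G-E(\cC)$ is covered, by $M\cup\cC$. Let $F\subseteq E(G)\cap E(\cC)$ be minimal such that $G'=G-F$ is covered, and put $\Pi=\Pi(G')$. Adding an edge keeps isolated sets isolated, so minimality gives $F\subseteq E(\Pi)$. Since $\chi(G)\le k+|F|+O(n^{0.248})$, we have $|F|\ge n^{0.249}/2$.

Let $\cS=\cC\cap\Pi$. Let $\cD$ consist of the sets $C\cap C'$, for $C\in\cC$ and $C'\in\Pi$, whose size lies in $[2,(1-\delta)a]$. Every other intersection of size at least two involves a set that is not isolated, so there are at most $3n^{0.1}$ of these. Consequently
\begin{equation}\label{eq:frag}
|\cS|+|\cD|\ge n^{0.248},
\end{equation}
and given $G',\cS,\cD$ there are at most $2^{e(\cS)+e(\cD)}e^{n^{0.11}}$ choices for $F$.

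We take a union bound over $G',\cS,\cD,F$. These determine $G=G'+F$, which has probability $2^{-\binom n2}$. This factor cancels the sum over $G'$. Let $\bl$ be the profile of $\cS$ and let $R=u-v(\bl)$. Given $G'$ and $\bl$, there are $\binom{\bk}{\bl}$ choices for $\cS$. Given $G$, the sample $M$ must be good, have profile $\bm$ and avoid $V(\cS)$. Since $W\ge1$, this has probability at most $P_R$, where $P_R=N_R\,g(\bm)$ if $R\le0.58u$, and $P_R=1$ otherwise. Given $M$, we apply Fact \ref{fact:pack} to $\cC$, using $(R)_v\ge(R/e)^v$. Altogether
\begin{equation}\label{eq:union}
\PP(\cB)\le e^{n^{0.11}}\sum_{\bl\le\bk}\binom{\bk}{\bl}^2\frac{P_R}{\Phi_u(\bl)}\,\max_\Pi\sum_{\cD}\prod_{D\in\cD}R\Bigl(\frac{ea}R\Bigr)^{|D|}2^{\binom{|D|}2},
\end{equation}
where $\cD$ satisfies \eqref{eq:frag} and $v(\cD)\le R$.

Put $A=\max\{1,n^{1-\delta/2}/R\}$. The members of $\Pi$ have at most $na^r$ subsets of size $r$. So even after inserting a factor $2^{|\cD|}$, the inner sum is at most
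\[A^R\exp\Bigl(2n^2\sum_{2\le r\le(1-\delta)a}\Bigl(\frac{ea^22^{r/2}}{AR}\Bigr)^r\Bigr)\le A^Re^{n^{0.1}}.\]
Indeed, the terms with $r\le10/\delta$ contribute at most $n^{\delta+o(1)}$ to the exponent. The others contribute $o(1)$, because $2^{r/2}\le n^{1-\delta}$.

\emph{Terms with $R>0.58u$.} Here $A=1$. We have $(u)_v\ge(e^{-1/4}u)^v$ for $v\le0.42u$, and $(u)_v\ge((1-o(1/a))u)^v$ for $v\le an^{0.99}$. By \eqref{eq:many},
\[\sum_{|\bl|=\ell}2^\ell\binom{\bk}{\bl}^2\frac1{\Phi_u(\bl)}\le\begin{cases}n^{(0.245+o(1))\ell}/\ell!&\text{if }\ell\le n^{0.99},\\ n^{0.97\ell}/\ell!\le1&\text{otherwise.}\end{cases}\]
Using \eqref{eq:frag}, these terms contribute at most $2^{-n^{0.248}}e^{n^{0.246}}$ to \eqref{eq:union}.

\emph{Terms with $R\le0.58u$.} Put $\gamma(L)=L-0.601\sqrt L-0.004$. By Lemmas \ref{lem:avoid} and \ref{lem:gain}, each term has logarithm at most
\[-R\gamma(L)+\min\{0.53R,\,0.021n\}+R\log A+o(RL).\]
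If $L\le1.5$, then $A=1$, $\gamma(L)\ge0.16L$ and $RL=uLe^{-L}\ge0.28n$, so $R\gamma(L)\ge0.044n$. If $L>1.5$ and $A=1$, then $\gamma(L)\ge L/2$ and $0.53\le0.36L$. If $A>1$, then $L\to\infty$ and $\log A\le(1-\delta/2)L+O(1)$. In each case the logarithm is $-\Omega(R)=-\Omega(n^{0.248})$. There are at most $n^a$ terms, so the proof is complete.
\end{proof}

\section{The fluctuations: adding one independent set}\label{sec:lin}

Put $s=\sum_{t=b}^ac_t^2\mu_t$. Then $s\sim\Lambda^2\sigma_n^2$ and $s\ge n^{1/2-o(1)}$. In this section we prove the following.

\begin{proposition}\label{prop:lin}
We have $\Var\bigl(\log W-\sum_{t=b}^ac_tX_t\bigr)=o(s)$.
\end{proposition}

The count $W$ depends only on the family of large independent sets, and it makes sense for any family of large sets. Adding a new $t$-set $B$ to the family multiplies $W$ by $1+Y_B$, where
\[Y_B=\langle z_t(M)\one\{B\subseteq U\}\rangle.\]
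Put $D_B=\log(1+Y_B)$ and $\beta_t=c_t+\log(1+\max_Mz_t(M))$. By Fact \ref{fact:g}, $\beta_a=O(c_a)$. If $b=a-1$, then $\beta_b=O(\min\{\log n,\,n^{0.241-\theta}\})$. When $B$ appears in an expectation and is not summed over, it is a uniformly random $t$-set.

By Fact \ref{fact:g} and Lemma \ref{lem:gibbs}(a) there are numbers $\lambda_t=\Theta(k/\mu_t)$ such that
\begin{equation}\label{eq:lambda}
z_t(M)\,\PP_B(B\subseteq U)\text{ is always }O(\lambda_t),\text{ and is }(1+o(1))\lambda_t\text{ whp for a Gibbs sample.}
\end{equation}
Hence $\E Y_B\sim\lambda_t$. If $b=a-1$ we may take $\lambda_b=q(y_*)k/\mu_b$. So $\lambda_b=\Theta(c_b)$, and $\lambda_b\sim c_b$ in the free case.

\subsection{From edges to independent sets}

A large independent set $B$ is \emph{lonely} if every large independent set that shares two vertices with $B$ is contained in $B$. Define
\[\cE=\sum_{\substack{B\ne B'\text{ large}\\|B\cap B'|\ge2}}\PP(B,B'\text{ are independent})\bigl(\beta_{|B|}\beta_{|B'|}+\beta_{|B|}^2\one\{B'\not\subseteq B\}\bigr).\]
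By \eqref{eq:pairs}, pairs of $a$-sets contribute at most $\mu_an^{-1+o(1)}$. If $b=a-1$, pairs of $b$-sets contribute at most $n^{2\theta+o(1)}\beta_b^2\le n^{0.483}$, nested pairs at most $n^{\theta+o(1)}\beta_b\le n^{0.242}$, and the remaining pairs at most $n^{2\theta-1+o(1)}$. Therefore
\begin{equation}\label{eq:err}
\cE\le sn^{-0.01}.
\end{equation}

\begin{lemma}\label{lem:reduce}
Put $K_t(\rho)=\E[(D_B(G)-c_t)(D_B(G^\rho)-c_t)]$ and $\omega_t(\rho)=\frac d{d\rho}\bigl(\frac{1+\rho}2\bigr)^{\binom t2}$. The function $f=\log W-\sum c_tX_t$ satisfies
\[\Var f\le2\sum_{t=b}^a\mu_t\int_0^1\omega_t(\rho)K_t(\rho)\,d\rho+o(s).\]
\end{lemma}
\begin{proof}
Let $\widetilde D_B$ be the average of $D_B$ over the pairs inside $B$. Put
\[h_e=\frac12\sum_{B\supseteq e}\one\{B\text{ is independent in }G-e\}\,(\widetilde D_B-c_{|B|}),\]
where the sum is over large sets. Suppose that $B\supseteq e$ is lonely in $G-e$. Changing pairs inside $B$ then affects no large independent sets other than $B$ and its subsets. So $\log W(G-e)-\log W(G+e)$ equals $\widetilde D_B+e^{-\Omega(a^2)}$, with a further error $O(a\beta_b)$ if $|B|>b$. In that case $B$ has $a-2$ large proper subsets containing $e$, none of them lonely. It follows that, for every graph,
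\[|\partial_ef-h_e|\le e^{-\Omega(a^2)}+O(1)\sum_{B\supseteq e}\beta_{|B|}\one\{B\text{ is independent and not lonely in }G-e\}.\]
Hence $\sum_e\E(\partial_ef-h_e)^2=O(a^2\cE)+o(1)=o(s)$.

By \eqref{eq:noise}, the right side of \eqref{eq:var} is a positive semidefinite quadratic form in $(\partial_ef)_e$, bounded by $\sum_e\E(\partial_ef)^2$. Therefore
\[\Var f\le2\int_0^1\sum_e\E[h_e(G)h_e(G^\rho)]\,d\rho+o(s).\]
Expand the product. The terms with two different sets contribute $O(a^2\cE)=o(s)$. Since $\widetilde D_B$ does not depend on the pairs inside $B$, the diagonal terms with $|B|=t$ sum to
\[\frac14\binom nt\binom t2\Bigl(\frac{1+\rho}4\Bigr)^{\binom t2-1}\E[(\widetilde D_B(G)-c_t)(\widetilde D_B(G^\rho)-c_t)].\]
By \eqref{eq:noise} this is at most $\mu_t\omega_t(\rho)K_t(\rho)$.
\end{proof}

Note that $\int_0^1\omega_t\le1$ and $\omega_t\le a^2$. By \eqref{eq:noise}, $K_t$ is nonnegative and nondecreasing.

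\begin{proof}[Proof of Proposition \ref{prop:lin} in the sparse and free cases]
We have $\E Y_B^2\le(1+o(1))\lambda_t^2$. In the free case this follows from Lemma \ref{lem:gibbs}(b), \eqref{eq:far} and \eqref{eq:lambda}. In the sparse case every allowed $M$ has $v(M)=o(n/a)$, so $Y_B\le(1+o(1))\lambda_a$. In both cases $Y_B/\lambda_t\to1$ in $L^2$.

For $t=a$ we have $\lambda_a\to\infty$ and $\log\lambda_a=c_a+O(1)$. So $D_B/c_a$ is bounded and tends to $1$ in probability. For $t=a-1$ in the free case we have $\lambda_t\sim c_t\to0$ and $|D_B-\log(1+c_t)|\le|Y_B-c_t|$. In each case $K_t(1)=o(c_t^2)$, and Lemma \ref{lem:reduce} applies.
\end{proof}

\subsection{The tight case}

We now assume that we are in the tight case. Since $\theta<0.12$, the term $t=a$ in Lemma \ref{lem:reduce} is $O(\mu_a\log^2n)=o(s)$. From here on $B$ has size $b$, and we drop the subscript $b$ from $c,\lambda,\mu,z,K$. Thus $c=n^{-\theta+o(1)}$. We must show that $\int\omega_bK=o(c^2)$.

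Two Gibbs samples from the same graph may now be near, so the argument above does not apply. We first show that very little noise is enough to separate them. The proof uses the positivity in \eqref{eq:noise}, as in \cite{Cha}; compare also \cite{HS}.

\begin{lemma}\label{lem:chaos}
If $1-\rho\ge n^{-\theta-\kappa}$, then Gibbs samples for $G$ and $G^\rho$ are far with probability at least $1-n^{-10}$.
\end{lemma}
\begin{proof}
Put $r=\lfloor n/(w'a^2)\rfloor\le n^{0.1}$ and
\[h(\rho)=\E\Bigl\langle\bigl(|M\cap M'|/\sqrt{|M||M'|}\bigr)^r\Bigr\rangle,\]
where the ratio is $0$ if a packing is empty. The kernel inside the average is an inner product of tensor powers. By \eqref{eq:noise}, $h$ is therefore a polynomial with nonnegative coefficients summing to at most $1$. Jensen's inequality gives $h(\rho^x)\le h(\rho)^x$ for $0<x\le1$.

For $\rho_1=1-w'/n$, Lemma \ref{lem:gibbs} gives $h(\rho_1)\le e^{-r}$. Take $x=n^{1-\theta-\kappa}/(2w')$. Then $\rho\le\rho_1^x$, and so $h(\rho)\le e^{-rx}=\exp(-n^{\kappa-o(1)})$. The kernel is at least $1/2$ on typical near pairs. Lemma \ref{lem:gibbs}(b) finishes the proof.
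\end{proof}

Put $\xi_B=Y_B/(1+Y_B)$, which is the probability that a Gibbs sample uses $B$ once it has been added. Define
\[J(M)=\langle z(M')\one\{M'\text{ is near }M\}\rangle,\]
where the average is over $M'$ only. Choose $G$, then a Gibbs sample $M$, then a uniformly random $b$-set $B\subseteq U$. Under this law,
\begin{equation}\label{eq:bias}
(1+Y_B)/(1+J(M))\to1\quad\text{in probability.}
\end{equation}
Indeed, by \eqref{eq:far} the packings far from $M$ contribute $O(\lambda)=o(1)$ to the mean of $Y_B$. A packing near $M$ avoids $B$ with probability $1-O(w'a^2/n)$. All other packings are negligible by Lemma \ref{lem:gibbs}. By \eqref{eq:lambda}, the law of $(G,B)$ here is within $o(1)$, in total variation, of the original law weighted by $Y_B/\E Y_B$.

The next lemma says that the increase of $\log W$ comes almost entirely from small steps. Its proof is a recurrence argument, in the spirit of the quasi-stationarity of Ruzmaikina and Aizenman \cite{RA}.

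\begin{lemma}\label{lem:nojump}
We have $\E(D_B-\xi_B)=o(c)$.
\end{lemma}
\begin{proof}
The function $(\log(1+y)-y/(1+y))/y$ is nonnegative and tends to $0$ at both $0$ and $\infty$. Since $\E Y_B=O(c)$, it is enough to show that $\PP(1/C\le Y_B\le C)=o(c)$ for each fixed $C>1$.

Fix $\eta>0$. Call $G$ \emph{diffuse} if the following hold:
\begin{itemize}
\item the packings with $J(M)\le2C$ have Gibbs measure at least $\eta$;
\item with probability at least $1-1/n$, two Gibbs samples are typical and are near or far.
\end{itemize}
The second condition holds whp. By \eqref{eq:bias},
\[\PP(1/C\le Y_B\le C,\ G\text{ is not diffuse})\le C\lambda(\eta+o(1)).\]
As $\eta$ is arbitrary, it remains to show that $\pi:=\PP(Y_B\ge1/C,\ G\text{ is diffuse})$ is $o(c)$.

Fix a large $L$ and put $T=\lfloor L/c\rfloor$. Starting from $G_0=G$, form $G_{i+1}$ by deleting all edges inside a uniformly random $b$-set $B_i$, for $0\le i<T$. As in \cite{HR}, the law of $(G_1,B_0)$ is that of $G$ and a uniformly random independent $b$-set, weighted by $X_b/\mu$. Also $\E|X_b/\mu-1|=O(\mu^{-1/2})$. So, up to total variation distance $O(T/\sqrt\mu)=o(1)$, each $G_i$ is distributed as $G$, and the reversed sequence is obtained by repeatedly resampling a uniformly random independent $b$-set. By \eqref{eq:pairs}, all these sets are lonely with probability $1-Tn^{\theta-1+o(1)}=1-o(1)$. Thus, up to an error $o(1)$, the reversed process deletes uniformly random $b$-sets from the family of large independent sets, of which $(1+o(1))\mu$ have size $b$.

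Call step $i$ a \emph{jump} if $G_i$ is diffuse and $Y_{B_i}(G_i)\ge1/C$. Let $N$ count the jumps. Each step is a jump with conditional probability $O(c)$. So
\[\E N=L\pi/c+o(1)\qquad\text{and}\qquad\E N^2=O(L^2).\]
Here and below, implied constants may depend on $C$ and $\eta$ but not on $L$.

Run the reversed process until it first reaches a diffuse graph, and take Gibbs averages in that graph. Define
\[Z_i=\Bigl\langle\frac{\one\{M\text{ survives the next }i\text{ deletions}\}}{\PP(M\text{ survives the next }i\text{ deletions})}\Bigr\rangle.\]
This is a nonnegative martingale with $Z_0=1$. For $i\le T$, a family of $m=O(k)$ sets of size $b$ survives with probability $e^{-im/\mu+o(1)}$. Typical packings have $m/\mu\sim c$. So $Z_i=e^{ic}W^{(i)}/W^{(0)}+o(1)$, where $W^{(i)}$ is the weighted count after $i$ deletions.

Consider the part of $Z_i$ that comes from packings with $J(M)\le2C$. It is a martingale whose initial value is at least $\eta$. By \eqref{eq:kappa}, typical packings have $z\ge n^\theta$. So the near pairs among the packings in this part have measure $o(1)$. Far pairs share $o(k)$ members, so their survivals are asymptotically independent. Hence this martingale has variance $o(1)$. By Doob's inequality, whp $Z_i\ge\eta/2$ throughout.

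On this event every later jump lowers $Z$ by at least $\eta/(3C+3)$. Burkholder's inequality \cite{Burk} states that a nonnegative martingale of mean $1$ satisfies $\PP(\sum(Z_{i+1}-Z_i)^2\ge x^2)=O(1/x)$. Therefore $\PP(N>\sqrt L)=O(L^{-1/4})+o(1)$. By the Cauchy--Schwarz inequality, $\E N=O(L^{7/8})+o(1)$. So $\limsup\pi/c=O(L^{-1/8})$, and $L$ is arbitrary.
\end{proof}

Put $\rho_0=1-a^{-3}$. For a function $h$ of the graph write $\overline h(G)=\E[h(G^{\sqrt{\rho_0}})\mid G]$. This operation is a contraction in $L^1$, and $\E\overline h^{\,2}=\E[h(G)h(G^{\rho_0})]$.

\begin{lemma}\label{lem:flat}
We have $\E|\overline{\xi_B}-c|=o(c)$.
\end{lemma}
\begin{proof}
We first show that $\overline{\xi_B}$ hardly depends on $B$. Put
\[\xi^*_B=\Bigl\langle\frac{z(M)\one\{B\subseteq U\}}{1+J(M)}\Bigr\rangle.\]
By \eqref{eq:bias}, $\E|\xi_B-\xi_B^*|=o(c)$. With $M,M'$ sampled from $G,G^{\rho_0}$, the expected variance of $\overline{\xi^*_B}$ over $B$ is at most
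\[\E\bigl\langle z(M)z(M')\,|\PP_B(B\subseteq U\cap U')-\PP_B(B\subseteq U)\PP_B(B\subseteq U')|\bigr\rangle.\]
This is $o(c^2)$ by Lemma \ref{lem:chaos} and \eqref{eq:far}. So $\E|\overline{\xi_B}-\overline\Psi|=o(c)$, where $\Psi(G)=\E_B\xi_B(G)$.

It remains to identify $\overline\Psi$. Let $I_B$ be the indicator that $B$ is independent, and let $\widetilde\xi_B$ be the average of $\xi_B$ over the pairs inside $B$. Suppose that $B$ is lonely after its edges are deleted. Then, up to $e^{-\Omega(a^2)}$, the number $\widetilde\xi_B$ equals $\xi_B$ if $I_B=0$, and equals $\langle\one\{B\in M\}\rangle$ if $I_B=1$. The expected number of independent $b$-sets that are not lonely is at most $n^{2\theta+o(1)}=o(k)$. Hence
\[\Theta:=\sum_B(I_B-\E I_B)\,\widetilde\xi_B\qquad\text{satisfies}\qquad\E\bigl|\Theta-\langle m_b\rangle+\mu\Psi\bigr|=o(k).\]

Order the pairs, and let $x_e$ be $1$ if $e$ is absent and $-1$ otherwise. Writing $I_B-\E I_B$ as a sum of martingale differences gives $\Theta=\sum_ex_eh_e$, where
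\[h_e=\sum_{B\supseteq e}\widetilde\xi_B\,\E[I_B\mid\text{the pairs before }e]\]
does not depend on $e$. By Jensen's inequality and \eqref{eq:pairs}, $\sum_e\E h_e^2\le\sum_e\E(\sum_{B\supseteq e}I_B)^2\le\mu n^{o(1)}$. Therefore
\[\E\overline\Theta^{\,2}=\sum_S\rho_0^{|S|}\Bigl(\sum_{e\in S}\hat h_e(S\setminus\{e\})\Bigr)^2\le\max_i(i\rho_0^i)\sum_e\E h_e^2\le\mu n^{o(1)}=o(k^2).\]
Finally $\E|\langle m_b\rangle-c\mu|=o(k)$ by Lemma \ref{lem:gibbs}(a). So $\E|\overline\Psi-c|=o(c)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin} in the tight case]
We split the integral of $\omega_bK$ into three ranges.

If $1-\rho<n^{-\theta-\kappa}$, we use $D_B^2\le Y_B$ to get $K(\rho)=O(c)$. This range contributes $O(a^2cn^{-\theta-\kappa})=o(c^2)$.

If $1-\rho\ge n^{-\theta-\kappa}$, Lemma \ref{lem:chaos} and \eqref{eq:far} give $\E[Y_B(G)Y_B(G^\rho)]\sim\lambda^2$. Since $0\le D_B\le Y_B$, we get $K(\rho)=O(c^2)$. So the part of this range with $\rho>\rho_0$ contributes $O(c^2/a)$.

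If $\rho\le\rho_0$, then $K(\rho)\le K(\rho_0)=\E(\overline{D_B}-c)^2$. By Lemmas \ref{lem:nojump} and \ref{lem:flat}, $\overline{D_B}/c\to1$ in $L^1$. Also $0\le\overline{D_B}\le\overline{Y_B}$, and the previous paragraph shows that $\overline{Y_B}/\lambda\to1$ in $L^2$. So $(\overline{D_B}/c)^2$ is uniformly integrable, and $K(\rho_0)=o(c^2)$. Lemma \ref{lem:reduce} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Put $S=s^{-1/2}\sum_{t=b}^ac_t(X_t-\mu_t)$.

\begin{fact}\label{fact:clt}
We have $S\to N(0,1)$ in distribution.
\end{fact}
\begin{proof}
Let $\Delta_t$ be the increase in $S$ when the edges inside a uniformly random $t$-set are deleted. The new graph has density $X_t/\mu_t$. So for real $x$,
\[\E[Se^{ixS}]=\sum_{t=b}^a\frac{c_t\mu_t}{\sqrt s}\,\E\bigl[e^{ixS}(e^{ix\Delta_t}-1)\bigr].\]
Every other new independent set shares a pair with the chosen set. So replacing $\Delta_t$ by $c_t/\sqrt s$ changes the right side by $O(|x|\cE/s)+o(1)$, which is $o(1)$ by \eqref{eq:err}. Since $c_t/\sqrt s\le\mu_t^{-1/2}\to0$, the characteristic function $\varphi$ of $S$ satisfies $\varphi'(x)=-x\varphi(x)+o(1)$, uniformly for bounded $x$. Hence $\varphi(x)\to e^{-x^2/2}$.
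\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For admissible $k$ we have $\log g_k(\emptyset)\le\E\log W_k\le\log\E W_k$. By Fact \ref{fact:g}(c) it follows that $\E\log W_k=o(n)$. The same fact gives $\log W_{k+1}-\log W_k=(1+o(1))\Lambda$, uniformly over graphs. A change of $o(n/\log^2n)$ in $k$ preserves admissibility. So there is an admissible $k_n$ with $\E\log W_{k_n}=O(\Lambda)$.

Fix a real $x$ and put $k=k_n+\lfloor x\sigma_n\rfloor$. Then $\E\log W_k=o(k)$, and Proposition \ref{prop:lin} gives
\[\log W_k=\sqrt s\,\bigl(S+x+o_{\PP}(1)\bigr).\]
Fix $\eta>0$. By Lemmas \ref{lem:lower} and \ref{lem:upper}, whp both of the following implications hold:
\[S+x\le-\eta\ \Longrightarrow\ \chi(G)>k,\qquad\qquad S+x\ge\eta\ \Longrightarrow\ \chi(G)\le k+n^{0.249}.\]
We have $\sigma_n\ge n^{1/4-o(1)}$, and $S$ is bounded in probability. Applying these implications on a finite grid of values of $x$ shows that
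\[(\chi(G)-k_n)/\sigma_n=-S+o_{\PP}(1).\]
Together with Fact \ref{fact:clt}, this proves the theorem when $b=a-1$. In the sparse case $S$ does not involve $X_{a-1}$. But then $c_{a-1}^2\Var X_{a-1}\le n^{1-\theta+o(1)}=o(s)$ by \eqref{eq:pairs}, so that term may be included.
\end{proof}

\section{Concluding Remarks}

\textbf{The narrowest distribution.} Suppose that $\theta$ stays away from $0$ and $1$. Since $\mu_{a-1}=\Theta(\mu_an/\log n)$, we have
\[\sigma_n^2=\Theta\Bigl(\frac{\mu_a}{\log^2n}+\frac n{\mu_a\log^5n}\Bigr).\]
So $\sigma_n$ is smallest when $\mu_a=\Theta(\sqrt n/\log^{3/2}n)$, where it has order $n^{1/4}/\log^{7/4}n$. This is the order predicted in \cite{HR}. We have proved convergence in distribution only, and have not shown that $\Var\chi\sim\sigma_n^2$.

\medskip\noindent
\textbf{The remaining values of $n$.} Theorem \ref{thm:main} does not apply when some $\mu_t$ lies between $\Omega(n/\log^2n)$ and $n^{1+o(1)}$. At the lower end of this range, a maximum independent set meets a bounded number of others on average. Choosing disjoint ones then resembles finding a largest independent set in a random graph of constant average degree. We expect the pattern of intersections to matter as much as the count.

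\begin{problem}
Is $\chi(G_{n,1/2})$ asymptotically normal when $\mu_a=\Theta(n/\log^2n)$? What is its limiting correlation with $X_a$?
\end{problem}

\noindent
\textbf{Other edge probabilities.} The estimates in Section \ref{sec:upper} use the fact that large classes cover at most $8\%$ of the vertices. This proportion grows with the edge probability.

\begin{problem}
Prove the analogue of Theorem \ref{thm:main} for $G_{n,p}$ for every fixed $p\le1-e^{-2}$.
\end{problem}

\begin{thebibliography}{99}
\bibitem{BMM} T. Bohman, M. Michelen and D. Mubayi. The largest $K_r$-free set of vertices in a random graph. arXiv:2603.16454, 2026.
\bibitem{B88} B. Bollob\'as. The chromatic number of random graphs. \emph{Combinatorica}, 8:49--55, 1988.
\bibitem{BE} B. Bollob\'as and P. Erd\H{o}s. Cliques in random graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 80:419--427, 1976.
\bibitem{Burk} D. L. Burkholder. Martingale transforms. \emph{Ann. Math. Statist.}, 37:1494--1504, 1966.
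\bibitem{Cha} S. Chatterjee. Chaos, concentration, and multiple valleys. arXiv:0810.4221, 2008.
\bibitem{Harris} T. E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.
\bibitem{H18} A. Heckel. The chromatic number of dense random graphs. \emph{Random Structures Algorithms}, 53:140--182, 2018.
\bibitem{H21} A. Heckel. Non-concentration of the chromatic number of a random graph. \emph{J. Amer. Math. Soc.}, 34:245--260, 2021.
\bibitem{HP} A. Heckel and K. Panagiotou. Colouring random graphs: Tame colourings. arXiv:2306.07253, 2023.
\bibitem{HR} A. Heckel and O. Riordan. How does the chromatic number of a random graph vary? \emph{J. Lond. Math. Soc.}, 108, 2023. arXiv:2103.14014.
\bibitem{HS} B. Huang and M. Sellke. Strong low degree hardness for stable local optima in spin glasses. Preprint, 2025.
\bibitem{Marton} K. Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.}, 6:556--571, 1996.
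\bibitem{Matula} D. W. Matula. The largest clique size in a random graph. Technical report, Southern Methodist University, 1976.
\bibitem{PP} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.}, 37:235--243, 2024.
\bibitem{RA} A. Ruzmaikina and M. Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. \emph{Ann. Probab.}, 33:82--113, 2005.
\bibitem{Scott} A. Scott. On the concentration of the chromatic number of random graphs. arXiv:0806.0178, 2008.
\bibitem{SS} E. Shamir and J. Spencer. Sharp concentration of the chromatic number on random graphs $G_{n,p}$. \emph{Combinatorica}, 7:121--129, 1987.
\bibitem{Yan} Z. Yan. Exponential tails for factors and the chromatic number of random graphs. arXiv:2609.12700, 2026.
\end{thebibliography}

\end{document}
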